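\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\renewcommand{\O}{\mathcal O}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Symplectic forms on simply connected six-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We establish the following existence theorem.

\begin{theorem}\label{main}
Let $M$ be a closed simply connected $6$-manifold with $b_2(M)\geq2$. If $M$ is almost complex and has a class $a\in H^2(M,\R)$ with $a^3\neq0$, then $M$ admits a symplectic form. Moreover, the classes of symplectic forms are dense in $H^2(M,\R)$, and $c_1^3$ takes infinitely many values on these forms.
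\end{theorem}

An almost complex structure and a class of non-zero top power are necessary for a closed manifold to be symplectic. That they suffice in every dimension $2n\geq6$ is Conjecture~6.1 of Eliashberg's survey \cite{eliashberg}. In dimension four they do not, by work of Taubes \cite{taubes}. The evidence for the conjecture has come from results which leave the manifold free to vary, or which allow singularities. Gompf \cite{gompf} realised all finitely presented fundamental groups, Halic \cite{halic} realised all admissible Chern numbers in dimension six, Eliashberg and Murphy \cite{EM} produced forms with a conical singularity, and Fine and Panov \cite{FP} showed that every closed oriented manifold of even dimension is dominated by a symplectic one.

In Theorem~\ref{main} the diffeomorphism type is prescribed, with no restriction on $b_3$ or on torsion in homology. For example, any connected sum of closed simply connected symplectic $6$-manifolds is symplectic, and so is $(\CP^2\#\CP^2)\times S^2$. The theorem does not settle the whole conjecture. It says nothing about $b_2=1$, other fundamental groups or higher dimensions, and it does not prescribe the almost complex structure or the exact class.

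We will exhibit $M$ as a symplectic sum \cite{gompf} of two copies of a projective threefold $Y$ along a surface $S$. Such a sum normally has a very large $H_3$. We remove it by first blowing up one copy along many spheres in $S$, most of them Lagrangian spheres made symplectic by a perturbation. Unwanted classes in $H_2$ are then removed by Dehn twists, and further Dehn twists create the torsion. The region between the two copies is modelled on McDuff's construction of circle actions from paths of reduced forms \cite{mcduff}, which Tolman \cite{tolman} applied to K3 surfaces. Gluing by an isometry which moves one lattice relative to the other is familiar from Kovalev's twisted connected sums \cite{kovalev}. To recognise the result we use the classification of $6$-manifolds.

\begin{theorem}[Wall \cite{wall}, Jupp \cite{jupp}, Kreck \cite{kreck}]\label{class}
Let $X,X'$ be closed simply connected oriented $6$-manifolds with the same Euler characteristic. Fix isomorphisms $H_2(X)\cong A\cong H_2(X')$ under which both second Stiefel--Whitney classes become the same map $w\colon A\to\Z/2$. This identification is induced by an orientation-preserving diffeomorphism in either of the following cases.
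\begin{enumerate}
\item[(a)] $A$ is free, and the cubic forms and first Pontryagin classes correspond.
\item[(b)] The maps $X,X'\to K(A,2)$ extend over an oriented bordism whose second Stiefel--Whitney class is the pull-back of $w$.
\end{enumerate}
\end{theorem}

Coefficients are integral unless stated otherwise. On a closed oriented $6$-manifold, Wu's formula and the index theorem give, for classes of degree two,
\begin{equation}\label{congruences}
z^2z'+zz'^2\equiv w_2zz' \bmod 2,\qquad W^3\equiv p_1W \bmod 48\quad\text{if }W\equiv w_2\bmod 2.
\end{equation}
We write $U$ for the hyperbolic plane. Every vector of $U^k$ can be moved into the first summand by an isometry. Hence any $j<k$ vectors in a lattice containing $U^k$ are orthogonal to a copy of $U^{k-j}$. An indefinite unimodular lattice contains $U^k$ for $k=\min b^\pm-1$.

We begin with the threefolds. Fix $r\in\{1,2\}$ and a positive integer $R$. A \emph{block} is a simply connected smooth projective threefold $Y$ with $H^3(Y)=0$, together with a smooth surface $S\subset Y$, satisfying the conditions below. Here $P=H^2(Y)$ and $L=H^2(S)$.
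\begin{enumerate}
\item[(B1)] $K_Y+S=r\kappa$ with $\kappa$ ample, and $S$ is a sum of fourteen very ample classes. The classes $\kappa,S$ are part of a basis of $P$.
\item[(B2)] For $d=12$ and $d=13$ there is a smooth rational curve $C\subset S$ with $\kappa\cdot C=d$, such that $\kappa,C$ are part of a basis of $L$.
\item[(B3)] $P=P_0\oplus P_1$, where $P_1$ contains $\kappa$, $S$ and a class $E_*$ with $\kappa^2E_*=1$. There are an integer $c>0$ and a form $\langle\,,\rangle$ on $P_0$, isomorphic to $U^R$, such that for $z,z'\in P_0$
\[
\kappa zz'=c\langle z,z'\rangle,\quad Szz'=(rc+2)\langle z,z'\rangle,\quad zE_*=0,\quad z\kappa^2=z\kappa S=zS^2=0.
\]
\item[(B4)] $\kappa S^2\geq Rc$ and $\min b^\pm(S)\geq 2b_2(Y)+\kappa S^2+R$.
\end{enumerate}
By the Lefschetz theorems, $S$ is simply connected and restriction identifies $P$ with a primitive non-degenerate sublattice of $L$. We identify $L$ with $H_2(S)$ and write a dot for its intersection form. Then $P^\perp$ is the kernel of $H_2(S)\to H_2(Y)$.

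\begin{proposition}\label{blocks}
Consider a sequence of pairs of integers $(V,\Pi)$ with $V$ even, $r^3V\equiv r\Pi\bmod48$, $V\to\infty$ and $\Pi/V\to0$. For all but finitely many of them there is a block with
\[
2\kappa^3=V,\qquad 2p_1(Y)\kappa-6\kappa S^2=\Pi .
\]
\end{proposition}

The proof uses a variant of Hirzebruch's Kummer covers \cite{hirzebruch}, followed by Persson's method of adjusting invariants with points of high multiplicity \cite{persson}.

\begin{proof}
We first construct a surface of positive signature with a very ample class much smaller than its canonical class. Let $e$ be a large odd integer; the symbols $\sim$ and $O$ refer to $e\to\infty$. The $e$ linear forms $x_0+tx_1+t^2x_2+t^4x_3$, for integers $|t|<e/2$, embed $\CP^3$ in $\CP^{e-1}$. Any three are independent and no five have a common zero. Four have a common zero exactly when their parameters sum to zero, which happens for $q_4\sim e^3/36$ quadruples.

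Take the preimage of this $\CP^3$ under the map raising all coordinates to the power $e$. It is a complete intersection of $e-4$ hypersurfaces of degree $e$, so it is simply connected and has degree $d_0=e^{e-4}$. It has $q_4d_0/e$ singular points, each a cone over a Fermat surface of degree $e$. Blowing them up gives a simply connected smooth threefold $Z$. If $\eta$ is the hyperplane class and $E$ the total exceptional divisor, then $\eta^3=d_0$, $E^3=q_4d_0$ and
\[
K_Z=(e^2-5e)\eta-(e-3)E,\qquad p_1(Z)=(e-(e-4)e^2)\eta^2+(5-e^2)E^2.
\]
The products of all but three of the coordinates generate the ideal sheaf of the singular set. So $(e-3)\eta-E$ is base point free and $H=(e-2)\eta-E$ is very ample. Let $F_0\in|H|$ be smooth. It is simply connected. Its canonical class
\[
K=(e-2)H-6\eta=(e-2)\big((e-3)\eta-E\big)+(e-8)\eta
\]
is base point free and congruent to $H$ modulo $2$. Put $D=H^3\sim35q_4d_0$. From $3\sigma(F_0)=p_1(Z)H-H^3$ we find that, on $F_0$,
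\[
H^2=D,\qquad KH\sim eD,\qquad K^2\sim e^2D,\qquad \sigma(F_0)\sim e^2D/105.
\]

Let $b$ be the least positive odd integer with $\sigma(F_0)-3b^2D-2bKH<-D$. Then $b/e$ tends to a positive limit. Let $F$ be the blow-up of $F_0$ at between one and four points, with total exceptional curve $E'$, and put
\[
B=bH-(13r+1)E',\qquad \kappa_F=(K_F+B)/r,\qquad \Theta=\sigma(F)-B^2-2r\kappa_FB .
\]
The class $\kappa_F$ is integral, $\Theta<0$ and $|\Theta|=O(eD)$.

Now blow up $F\times\CP^1$ at $J_d$ points ``of type $d$'', for $d=12,13,14,15$. Call the result $Y$, write $E_d$ for the sum of the exceptional planes of type $d$, and write $\xi$ for the class of $F\times\mathrm{pt}$. Set
\[
\kappa=\kappa_F+c\xi-\sum dE_d,\qquad S=B+(rc+2)\xi-\sum(rd+2)E_d ,
\]
so that $K_Y+S=r\kappa$. Put $\chi=\chi(Y,r\kappa)-\chi(\O_Y)$. By Riemann--Roch, the required equations say that $(\kappa^3,\chi)$ is the integer point $(V/2,(r^3V-r\Pi)/48)$. We have
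\begin{gather*}
\kappa^3=3c\kappa_F^2-\sum d^3J_d,\qquad
\chi=(rc+1)\chi(F,r\kappa_F)-\chi(\O_F)-\sum\tbinom{rd+2}{3}J_d,\\
r^3\kappa^3/24-\chi=rc\,\Theta/8+\sum\psi_dJ_d+\text{const},\qquad \psi_d=\tbinom{rd+2}3-r^3d^3/24>0 .
\end{gather*}
Fix large values of $J_{13},J_{14},J_{15}$ and solve for real $c$ and $J_{12}$. As $\Pi/V\to0$, we get $c\to\infty$ and $J_{12}/c\to r|\Theta|/8\psi_{12}$. Round $c$ to an even integer and $J_{12}$ to an integer. The error in $(\kappa^3,\chi)$ is bounded in terms of $F$ alone.

The four vectors $(d^3,\binom{rd+2}3)$ generate the same group as those with $d=0,1,2,3$, namely $\Z^2$ if $r=1$ and $\Z\oplus4\Z$ if $r=2$. In the second case, each blow-up of $F_0$ lowers $\chi(F,2\kappa_F)$ by the odd number $\binom{27}2$, so we can choose the number of blow-ups to make $\chi$ correct modulo $4$. A bounded change in the $J_d$ now removes the error, leaving all $J_d\geq2$ and $\sum J_d=O(ceD)$.

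It remains to place the points. Put $b'=\lfloor e^{3/4}\rfloor$. Distribute the points of each type among fibres $F\times\mathrm{pt}$, away from $E'$. Each fibre used receives either the $b'^2D$ intersection points of two general curves in $|b'H|$ or, for the remainder, a single point. For large $c$ this takes $m=O(c/\sqrt e)$ fibres. The classes $G_d=b'H+m\xi-E_d$ and $4H-E'$ are base point free, and
\[
H'=H+\xi+(4H-E')+\sum G_d
\]
is very ample. For large $e$, both $S-14H'$ and $r\kappa-H'$ are non-negative integer combinations of $K$, $H$, $\xi$, $4H-E'$ and the $G_d$. The pair $(\kappa,K_Y)$ takes the values $(13,-1)$, $(12,-2)$ and $(13,-2)$ on a component of $E'$ and on lines in exceptional planes. This proves (B1).

Take lines in four exceptional planes, two of type $12$ and two of type $13$. They are lines in the embedding by $H'$, so their ideal sheaf twisted by $S$ is globally generated. By Bertini's theorem we may choose $S$ smooth and containing them. Each line has degree $-1$ on the class of its own plane. It is also disjoint from two lines whose $\kappa$-degrees differ by one. This gives (B2).

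For (B3), take $P_0=U^R\subset H^2(F_0)$ orthogonal to $K$ and $H$, and let $E_*$ be a combination of planes of types $12$ and $13$. Finally,
\[
\kappa S^2\sim ce^2D/105,\qquad b_2(Y)=O(ceD),\qquad K_S^2\geq(1-o(1))ce^2D .
\]
The Bogomolov--Miyaoka--Yau inequality gives $\min b^\pm(S)\geq K_S^2/9-1$, and (B4) follows.
\end{proof}

Give a block $Y$ a K\"ahler form in the class $\kappa$, with restriction $\omega_0$ to $S$. Our next task is to show that $(S,\omega_0)$ has many Lagrangian spheres. This rests on three theorems about monodromy.

An $r$-spin structure $\phi$ on a curve $\Gamma$ is an $r$th root of its canonical bundle. It assigns a winding number in $\Z/r$ to each oriented simple closed curve, and the winding numbers around the boundary of a subsurface add up to its Euler characteristic. A curve is \emph{admissible} if it is non-separating and has winding number zero. In genus at least five, the stabiliser $\Mod[\phi]$ in the mapping class group is transitive on admissible curves \cite{salter}.

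\begin{theorem}[Banerjee--Salter \cite{BS}]\label{bs}
Let $\Gamma$ be a smooth curve on a simply connected smooth projective surface, whose class is a sum of seven very ample classes. Let $\phi$ be induced by the maximal root of $K+\Gamma$. The monodromy group of $|\Gamma|$ is $\Mod[\phi]$, and its non-separating vanishing cycles are exactly the admissible curves.
\end{theorem}

\begin{theorem}[Calderon--Salter \cite{CS}]\label{cs}
Let $\phi$ be an $r$-spin structure in genus $g\geq5$, with $r<2g-2$, and let $\tilde\phi$ be a $(2g-2)$-spin structure lifting it. Then $\Mod[\tilde\phi]$ is generated by the twists in an explicit tree-like configuration of $2g$ admissible curves forming a basis of $H_1$. Adding the twist in any curve of $\tilde\phi$-winding number $\pm r$ generates $\Mod[\phi]$.
\end{theorem}

\begin{theorem}[Ebeling \cite{ebeling}; see also \cite{beauville}]\label{eb}
Let $\Delta$ be a set of vectors of square $-2$ which generates a non-degenerate even lattice $N$ and is a single orbit of the group $\mathcal W$ generated by its reflections. Suppose that $\Delta$ contains the vanishing cycles of the singularity $x^3+y^3+z^4$. Then $N$ contains $U^2$ and $\Delta=\{v:v^2=-2,\ v\cdot N=\Z\}$. The group $\mathcal W$ consists of all isometries which act trivially on $N^*/N$ and preserve the orientation of maximal positive subspaces.
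\end{theorem}

By (B1), $S$ is linearly equivalent to $S_1+S_2$, where each $S_i$ is a smooth surface whose class is a sum of seven very ample classes. We take them to meet transversely, in a curve $\Gamma$ of genus at least $25$. The class $\kappa$ is primitive on each $S_i$, so Theorem~\ref{bs} applies to $\Gamma\subset S_1$ and $\Gamma\subset S_2$ with the same $r$-spin structure $\phi$.

A path in $|\Gamma|$ ending at an irreducible nodal curve gives a \emph{thimble} in $S_i$. To obtain it, take the small Lagrangian thimble near the node and carry it back by a symplectic isotopy of $S_i$ following the path. This is an embedded Lagrangian disc meeting $\Gamma$ exactly along its boundary, where its inward normal is not tangent to $\Gamma$. The next lemma is a version of the matching sphere construction.

\begin{lemma}\label{gluing}
Let $D_1\subset S_1$ and $D_2\subset S_2$ be thimbles whose oriented boundaries are isotopic in $\Gamma$, and let $A$ be the annulus swept out by the isotopy. Then the class of $D_1+A-D_2$ in $H_2(Y)$ is the image of a Lagrangian sphere $v\subset S$ with $v\cdot P^\perp=\Z$.
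\end{lemma}

\begin{proof}
The bundle $r\kappa$ restricts to $K_{S_i}(\Gamma)$ on $S_i$ and to $K_\Gamma$ on $\Gamma$. Since $D_i$ is totally real, its dual is trivialised over $D_i$ by a tangent bivector which vanishes to first order on the boundary. On $\partial D_i$ this is the trivialisation by the tangent vector, which extends over $A$. So $\kappa$ vanishes on $D_1+A-D_2$, and $A$ has zero area. The boundaries are therefore Hamiltonian isotopic. Extending the isotopy to $S_2$, we may assume that they are the same curve $\gamma$.

Let $s_i$ define $S_i$, let $s$ be a general section of $\O(S)$ and put $f=s_1s_2/s$. The Hessian of $f$, evaluated on the inward normals of the two discs, is a map $\gamma\to\C^*$. Moving both discs by a Hamiltonian isotopy which pushes $\gamma$ across a zero of $s$ changes its degree by $\pm1$. Both signs occur because $\gamma$ is non-separating, so we can make the degree zero. A Hamiltonian on $S_2$ of the form $\psi|s_1|^2$ fixes $\Gamma$ and rotates its normal planes by arbitrary angles. Using one, we make the Hessian real and positive.

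Near $\gamma$ we can now write $f=z_1z_2$, where $(z_1,z_2)$ is a smooth submersion to $\C^2$ with symplectic fibres, $D_1$ lies over $\R_{\geq0}\times0$ and $D_2$ lies over $0\times\R_{\geq0}$. Being isotropic, the discs are swept out near $\gamma$ by symplectic parallel transport along this broken line.

For small $\epsilon>0$ the surface $S_\epsilon=\{s_1s_2=\epsilon s\}$ is smooth. Parallel transport of a circle along the real hyperbola $z_1z_2=\epsilon$ gives a Lagrangian annulus in $S_\epsilon$. The transport maps converge smoothly to those of the broken line as $\epsilon\to0$. Away from $\Gamma$, the surface $S_\epsilon$ converges smoothly to $S_1\cup S_2$. So by Moser's argument it contains Lagrangian discs close to the $D_i$ with thin collars removed. On the two overlaps, the annulus differs from these discs by small closed $1$-forms. Moving the initial circle slightly makes the first form exact. The period of the second is then the value of $\kappa$ on $D_1-D_2$, which is zero. Cutting off primitives joins the three pieces into an embedded Lagrangian sphere.

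Take a curve in $\Gamma$ crossing $\gamma$ once. The torus of small normal circles over it in $S_1$, pushed to $S_\epsilon$, meets the sphere once and bounds in $Y$. Finally, $S_\epsilon$ is carried to $S$ by a symplectic isotopy.
\end{proof}

\begin{proposition}\label{flexible}
Let $(Y,S)$ be a block.
\begin{enumerate}
\item[(a)] Every $v\in\kappa^\perp\subset L$ with $v^2=-2$ and $v\cdot\kappa^\perp=\Z$ is the class of a Lagrangian sphere.
\item[(b)] Let $N\subset L$ be a primitive non-degenerate sublattice containing $\kappa$, of rank less than $\min b^\pm(S)-1$. Every primitive isometric embedding $N\to L$ fixing $\kappa$ is induced by a symplectomorphism of $(S,\omega_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Lambda\subset H_2(Y)$ be generated by the classes of Lemma~\ref{gluing}. We first show that $H_2(Y)/\Lambda$ is cyclic. Each oriented admissible curve $\gamma$ bounds a chain $\Delta_\gamma$, made of a thimble in $S_1$ and an annulus in $\Gamma$. Two choices differ by an element of $\Lambda$, since both can be compared with one thimble in $S_2$.

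Call a planar subsurface $\Omega\subset\Gamma$ a \emph{tile} if it has connected complement and $r+2$ boundary curves, all admissible. Capping it with the chains $\Delta_\gamma$ gives a class $[\Omega]\in H_2(Y)/\Lambda$. Monodromy is realised by isotopies of $S_1$, so $[\Omega]$ depends only on the $\Mod[\phi]$-orbit of $\Omega$.

There is only one orbit. For $r=1$ this is the classification of surfaces. For $r=2$, let $q$ be the quadratic form of $\phi$, so that admissible curves have $q=1$. A diffeomorphism taking $\Omega$ to another tile pulls $q$ back to $q+\langle u,\cdot\rangle$. Here $u\in H_1(\Gamma,\Z/2)$ is orthogonal to the curves of $\partial\Omega$, and $q(u)=0$ because the Arf invariants agree. So $u$ is represented by a simple curve disjoint from $\Omega$, and the twist in it corrects the discrepancy.

Next, $\Gamma$ is a union of tiles. Cut it into planar pieces along a system of curves whose dual graph is simple, $2$-connected and $(r+2)$-valent. For $r=2$ the valence is even, so there are quadratic forms of both Arf invariants equal to $1$ on all these curves. We can therefore move the system by a diffeomorphism to make it admissible. Hence $[\Gamma]$ is a multiple of $[\Omega]$.

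Now apply Theorem~\ref{cs}. Join $r+1$ disjoint curves of the generating configuration by bands to form a tile. Its last boundary curve has $\tilde\phi$-winding number $-r$, so the twists in this curve and the $2g$ curves generate $\Mod[\phi]$. Thimbles generate $H_2(S_1,\Gamma)$ by Lefschetz theory \cite{lamotke}, and this group maps onto $H_2(Y,\Gamma)$. By transitivity on admissible curves and the Picard--Lefschetz formula, the $2g+1$ corresponding chains $\Delta_\gamma$ generate $H_2(Y,\Gamma)/\Lambda$. The last may be replaced by $[\Omega]$, and the others map to a basis of $H_1(\Gamma)$. So $[\Omega]$ and $[\Gamma]$ generate $H_2(Y)/\Lambda$, which is therefore cyclic. As $\kappa$ maps it onto $\Z$, we conclude that $\Lambda=\ker\kappa$.

The vanishing cycles of $|S|$ are Lagrangian spheres. They generate $P^\perp$ and form a single orbit under their reflections. Since $S$ is $14$-jet ample, $|S|$ contains a versal deformation of $x^3+y^3+z^4$, so Theorem~\ref{eb} applies to $P^\perp$. Let $v$ be a sphere from Lemma~\ref{gluing}. There are a hyperbolic plane in $P^\perp$ orthogonal to $v$ and a vector of $P^\perp$ having product $1$ with $v$. Adjusting the vector by an element of the plane gives a vanishing cycle having product $1$ with $v$. So $v$ lies in the orbit of the vanishing cycles under the group generated by all these Dehn twists. This orbit generates $\kappa^\perp$, and a second application of Theorem~\ref{eb} proves (a).

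For (b), the orthogonal complements of $N$ and of its image are even and indefinite, of the same signature. Their discriminant quadratic forms are identified, being determined by $N$ and the characteristic vector $r\kappa$. Their rank is at least $\rank N+2$, so the embedding extends to an isometry of $L$ by \cite[Theorem~1.14.2]{nikulin}. Since it fixes $\kappa$, this isometry acts trivially on the discriminant group of $\kappa^\perp$. Compose it, if necessary, with the reflection in a vector of square $2$ orthogonal to $N$. By Theorem~\ref{eb} it is then a product of Dehn twists.
\end{proof}

We turn to the symplectic sum. A \emph{system} on a free abelian group is a pair $(\mu,p)$ of an integral symmetric trilinear form and an integral linear form. We often write $\mu$ as a cubic polynomial. The cup product and $p_1$ define a system $\mathbf s_X$ on $H^2$ of a closed oriented $6$-manifold $X$.

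Let $\varphi$ be a symplectomorphism of $(S,\omega_0)$. Let $C_1,\dots,C_N$ be oriented embedded spheres in $S$, each either symplectic or Lagrangian; they may intersect or coincide. Define maps $P\oplus P\oplus\Z^N\to L$ by
\[
\rho_j(y,y',t)=y+\sum_{i\leq j}t_iC_i,\qquad T(y,y',t)=\rho_N(y,y',t)-\varphi(y'),
\]
and put
\[
h=(\kappa,\kappa,0),\qquad \tau=(S,-S,-1,\dots,-1),\qquad b_j=\rho_{j-1}(\,\cdot\,)\cdot C_j .
\]
For linear forms $t$ and $b$, define the system
\[
\mathbf w(t,b)=(-3t^2b-\nu t^3,\ -3b-\nu t),\qquad\text{where }\nu=b(\tau)-2-rb(h).
\]

\begin{proposition}\label{sum}
Suppose that $\tau\in\ker T$, and that some $x\in\ker T$ satisfies $t_1(x)<\dots<t_N(x)$ and
\begin{equation}\label{area}
b_j(x)+t_j(x)b_j(\tau)>0\quad\text{whenever $C_j$ is Lagrangian.}
\end{equation}
Then there is a closed simply connected $6$-manifold $X$ with
\[
H^2(X)=\ker T/\Z\tau,\qquad H_2(X)=\ker(\tau\colon\coker T^*\to\Z),\qquad b_3(X)=2\rank\coker T.
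\]
For all small $\delta>0$ it has a symplectic form in the class $h+\delta x$, with $c_1=-rh$. On $\ker T$,
\begin{equation}\label{system}
\mathbf s_X=y^*\mathbf s_Y+y'^*\mathbf s_Y+\sum\mathbf w(t_j,b_j).
\end{equation}
\end{proposition}

\begin{proof}
Put $Y_0=Y$ and let $Y_j$ be the blow-up of $Y_{j-1}$ along $C_j\subset S$, with exceptional class $E_j$. The proper transform of $S$ is again $S$, and $E_j$ restricts on it to $C_j$. A vector $(y,y',t)$ defines the class $y+\sum_{i\leq j}t_iE_i$ on $Y_j$, whose restriction to $S$ is $\rho_j(y,y',t)$. The vector $\tau$ defines the class of $S$. Since $T\tau=0$, the map $\varphi$ identifies $S\subset Y$ with $S\subset Y_N$ so that the normal bundles are opposite. Let $X$ be the sum of $Y_N$ and $Y$ along $S$.

To construct the form we use two operations on a symplectic manifold containing $S$ with normal Euler class $\mathbf e$. First, let $\omega_s$, $0\leq s\leq\ell$, be a path of symplectic forms on $S$ which starts at the given one and has $[\dot\omega_s]=\mathbf e$. Choose connections $\alpha_s$ on the normal circle bundle $Q$ with $d\alpha_s=\dot\omega_s$. Inserting the collar $(Q\times[0,\ell],\omega_s+ds\wedge\alpha_s)$ adds $\ell[S]$ to the symplectic class and changes the form on $S$ to $\omega_\ell$. Second, we can blow up a symplectic sphere in $S$ with small size $\epsilon$. The new form is the pull-back of the old one plus $\epsilon$ times a fixed closed form in the class $-E$, so the form on $S$ changes by $O(\epsilon)$.

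Fix a convex $C^0$-neighbourhood $\mathcal U$ of $\omega_0$ consisting of symplectic forms which are positive on the symplectic $C_j$. For small $\delta$, the class $\rho_{j-1}(h+\delta(x+t_j(x)\tau))$ contains a form in $\mathcal U$ which is positive on $C_j$. In the Lagrangian case, add to $\omega_0$ a small multiple of a closed form restricting to an area form on $C_j$; this is possible by \eqref{area}.

Start with a form on $Y$, close to the K\"ahler form, in the class $h+\delta(x+s\tau)$ with $s<t_1(x)$. Use the first operation, along a path in $\mathcal U$, to increase $s$ to $t_1(x)+\epsilon$ and make $C_1$ symplectic. This can be done continuously in $\epsilon\geq0$. For small $\epsilon$ we may then blow up $C_1$ with size $\delta\epsilon$. The result is a form on $Y_1$ in the class $h+\delta(x+s\tau)$, with $s=t_1(x)+\epsilon$, whose restriction lies in $\mathcal U$. Repeat this for $C_2,\dots,C_N$. Finally, increase $s$ to $t_N(x)+1$ and give the second copy of $Y$ a form near the K\"ahler form in the class $y'(h+\delta(x+s\tau))$. The two restrictions to $S$ are cohomologous, so the last path can be chosen to make them equal. Gompf's theorem \cite{gompf} gives the form on $X$.

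The Euler class $S\in L$ is primitive, so the circle bundle $Q$ is simply connected. Hence so are $Y_N\setminus S$, $Y\setminus S$ and $X$. The second cohomology groups of the two complements and of $Q$ are those of $Y_N$, $Y$ and $S$ modulo the class of $S$, and they are free. The Mayer--Vietoris sequence now gives $H^2(X)$ and $H_2(X)$. It also identifies $[\omega]$ and $c_1$ from their restrictions to the two sides. The value of $b_3$ follows from $\chi(X)=2\chi(Y)+2N-2\chi(S)$.

For a hypersurface $V$ dual to a class $z$ we have $p_1z=3\sigma(V)+z^3$. Both terms add under the sum, so $\mathbf s_X=\mathbf s_{Y_N}+\mathbf s_Y$. The normal bundle of $C_j$ in $Y_{j-1}$ has degree $C_j^2+b_j(\tau)$, which is the number $\nu$ above. Thus $E_j^3=p_1E_j=-\nu$. For a class $z$ on $Y_{j-1}$ we have $z^2E_j=0$ and $zE_j^2=-z\cdot C_j$, and the blow-up lowers $p_1z$ by $3z\cdot C_j$. This proves \eqref{system}.
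\end{proof}

The last ingredient describes what the Lagrangian spheres can contribute to \eqref{system}. Let $G=\Z h\oplus G_0\oplus\Z\tau$ be a finitely generated free abelian group, with a primitive vector $x\in G_0$. Let $\theta$ be the coordinate dual to $\tau$. We extend elements of $G_0^*$ by zero, and to $s\in G_0^*$ we associate $t=s-\theta$.

Any system $(\mu,p)=\mathbf w(t,b)$ with $t$ of this form satisfies
\begin{equation}\label{wallcong}
\mu(\tau)=p(\tau),\qquad \mu(W)\equiv p(W)\bmod 48\quad\text{for }W\equiv rh+\tau\bmod2.
\end{equation}
Indeed, $\mu-p=-(t^2-1)(3b+\nu t)$, where $t(W)$ is odd and $b(W)\equiv\nu\bmod 2$. When $b(h)=0$ we can write $b=a-(g-1)t$ with $a\in G_0^*$ and $g\in\Z$. The system $\mathbf w(t,b)$ then becomes
\[
\mathbf l(s,a,g)=(-3t^2a+2gt^3,\ -3a+2gt),
\]
and \eqref{area} becomes $a(x)>0$. For a system $(\mu,p)$ put $\alpha(\mu,p)=\frac12(\mu(\tau,\tau,\cdot)-p)$. Then $\alpha(\mathbf w(t,b))=b+b(\tau)t$, and in particular $\alpha(\mathbf l(s,a,g))=a$.

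Let $\mathcal D$ be the group of systems which satisfy \eqref{wallcong} and have $\mu(h,\cdot,\cdot)=0$ and $p(h)=0$.

\begin{lemma}\label{cubics}
There are a finite set $\Sigma\subset G_0^*$ and a constant $c_0$ with the following properties. The set $\Sigma$ contains $0$ and a basis, and the numbers $s(x)$, $s\in\Sigma$, are distinct. Every $\mathbf d\in\mathcal D$ with $\alpha(\mathbf d)(x)>c_0$ can be written as $\sum_{s\in\Sigma}\mathbf l(s,a_s,g_s)$ with all $a_s(x)>0$. The size of $\Sigma$ depends only on the rank of $G$.
\end{lemma}

\begin{proof}
We first show that the systems $\mathbf l(s,a,g)$ generate $\mathcal D$. For an element of $\mathcal D$, taking $W=2z+rh+\tau$ gives
\[
4\mu(z,z,z)+6\mu(\tau,z,z)+3\mu(\tau,\tau,z)\equiv p(z)\bmod24 .
\]
Comparing $z$ with $-z$ shows that $\mu(\tau,z,z)$ is always even. We can therefore remove $\mu(\tau,\tau,\cdot)$ using $\mathbf l(0,a,g)$. We can then remove $\mu(\tau,\cdot,\cdot)$ using the differences $\mathbf l(s,a,0)-\mathbf l(0,a,0)$, for which $\mu(\tau,z,z)=2s(z)a(z)$.

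What remains is a system on $G_0$ with $4\mu(z)\equiv p(z)\bmod24$. In coordinates $s_i$, this implies $\mu_{iij}\equiv\mu_{ijj}\bmod2$. Such systems are generated by those of the form $(s^3,4s)$: use $s=s_i+s_j+s_k$, then $s=s_i\pm s_j$, then $s=s_i$ and $s=2s_i$. The claim now follows from the identity
\[
\mathbf l(0,s,-1)+\mathbf l(s,s,1)=-(s^3,4s).
\]

Choose a finite set $\Sigma$, with distinct values on $x$, which contains $0$ and a basis and lies on no affine cubic hypersurface. The systems $\mathbf l(s,0,1)$, $s\in\Sigma$, then span $\ker\alpha\subset\mathcal D$ rationally. So the $\mathbf l(s,a,g)$ with $s\in\Sigma$ generate a subgroup of finite index in $\mathcal D$. Since $\mathbf l$ is polynomial in $s$, its class modulo this subgroup depends only on $s$ modulo some integer. Enlarge $\Sigma$ to meet every residue class, keeping the values on $x$ distinct. The subgroup is now all of $\mathcal D$.

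Choose $m>0$ so that $m\ker\alpha$ lies in the integer span of the $\mathbf l(s,0,1)$. At the cost of changing the $g_s$, we may then transfer any element of $mG_0^*$ from $a_0$ to $a_s$. So we can arrange $0<a_s(x)\leq m$ for $s\neq0$. As $\sum a_s=\alpha(\mathbf d)$, the lemma holds with $c_0=m|\Sigma|$. The last assertion holds because the pair $(G_0,x)$ is determined up to isomorphism by its rank.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Orient $M$. Every class in $H_3(M)$ is represented by an embedded sphere with trivial normal bundle, and surgery on a class $\beta$ replaces $H_3$ by $\beta^\perp/\Z\beta$. So finitely many surgeries give a simply connected manifold $M_0$ with $H_3(M_0)=0$, and hence with torsion-free homology. Conversely, $M$ is obtained from $M_0$ by surgeries on $2$-spheres, in classes $u_1,\dots,u_q$ say. Thus
\[
H_2(M)=H_2(M_0)/(u_1,\dots,u_q),\qquad \chi(M)=\chi(M_0)-2q,
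\]
and $H^2(M)\subset H^2(M_0)$ is the annihilator of the $u_i$. Put $n=b_2(M_0)$ and fix $R$ large in terms of $n$ and $q$.

If $w_2(M)\neq0$, put $r=1$ and consider primitive classes $h\in H^2(M)$ lifting $w_2$. They exist because $M$ is almost complex and $b_2\geq2$. Applying \eqref{congruences} to $h$ and $3h$ shows that $h^3$ is even. If $w_2(M)=0$, put $r=2$. The cube is then additive modulo $2$, so it is even on some non-zero residue class, and we consider primitive $h$ in that class. In both cases $rh\equiv w_2(M_0)$, and the directions of these $h$ are dense.

Let $h$ tend to infinity towards any direction of positive cube. By Proposition~\ref{blocks}, there is eventually a block with
\begin{equation}\label{match}
2\kappa^3=h^3,\qquad 2p_1(Y)\kappa-6\kappa S^2=p_1(M_0)h.
\end{equation}
Fix such an $h$ and such a block. Write $H^2(M_0)=\Z h\oplus G_0$, where $G_0$ has a basis $z_1,\dots,z_{n-1}$ with $x=z_1\in H^2(M)$. Put $G=H^2(M_0)\oplus\Z\tau$, and pull $\mathbf s_{M_0}$ back to $G$ by the projection. We will choose the terms on the right of \eqref{system} abstractly, as systems on $G$, and then realise them in $L$.

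\medskip
\emph{The maps $y,y'$ and the symplectic spheres.} Let $e_i,f_i$ be a hyperbolic basis of $P_0$. For a symmetric integer matrix $(\beta_{ij})$, define primitive embeddings $y,y'\colon G\to P$ by
\begin{gather*}
y(h)=y'(h)=\kappa,\qquad y(\tau)=-y'(\tau)=S,\\
y(z_i)=(h^2z_i)E_*+e_i+\sum_j\beta_{ij}f_j,\qquad y'(z_i)=e_i .
\end{gather*}
Consider the symmetric form
\[
\Phi(z,z')=\kappa\,y(z)y(z')+\kappa\,y'(z)y'(z')-hzz'
\]
on $G$. It satisfies $\Phi(h,\cdot)=0$ and $\Phi(\tau,\tau)=2\kappa S^2$. Wu's formula, on $Y$ and on $M_0$, gives $\Phi(z,z)\equiv\Phi(\tau,z)\bmod2$. By varying $(\beta_{ij})$ we can add $2c$ times any symmetric form on $G_0$. We claim that we can arrange
\begin{equation}\label{hessian}
\Phi=\sum d_jt_j^2,\qquad d_j\in\{12,13\},\quad t_j=s_j-\theta,\quad s_j\in G_0^*,
\end{equation}
with both values of $d_j$ occurring, and with the $s_j(x)$ different from each other and from the values of $\Sigma$ on $x$.

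The forms on $G/\Z h$ with the stated parity are generated by the $(s-\theta)^2$, where $s$ is $0$, plus or minus a coordinate, or a sum of two coordinates. Since $12$ and $13$ are coprime, we can solve \eqref{hessian} modulo $2c$ using each pair $(d,s)$ fewer than $2c$ times. By (B4), the deficit in $\Phi(\tau,\tau)$ is then a large multiple of $2c$. Remove it by adding terms with $s_j=0$, of both degrees, in batches of $2c$. Next change the $s_j$ by elements of $2cG_0^*$ to make $\Phi(\tau,\cdot)$ correct. This is a single condition on $\sum d_js_j$, so the $s_j(x)$ can be made distinct as required. The remaining discrepancy is $2c$ times a form on $G_0$, and is removed by the choice of $(\beta_{ij})$. The number $N_1$ of terms in \eqref{hessian} is at most $\kappa S^2$. For each of them choose $b_j\in G^*$ with $b_j(h)=d_j$.

\medskip
\emph{The Lagrangian spheres.} Put
\[
k=b_2(S)-q-2b_2(Y)-N_1-|\Sigma|+n+1,
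\]
which is positive by (B4). Introduce $k$ further pairs $(t_j,b_j)$, which we number $1,\dots,k$. Choose $t_j=s_j-\theta$ so that the $t_j(x)$ increase and lie below the values on $x$ of $\Sigma$ and of all the previous $s_j$. Choose $b_1$ with $b_1(h)=0$ and put $b_{j+1}=b_j-2t_j$. Take $b_1(x)$ so large that \eqref{area} holds for all $j\leq k$. These pairs will correspond to $k$ copies of one sphere.

Summing over the $N_1+k$ pairs, set
\[
\mathbf d=\mathbf s_{M_0}-y^*\mathbf s_Y-y'^*\mathbf s_Y-\sum\mathbf w(t_j,b_j).
\]
Both $y$ and $y'$ send $rh+\tau$ to a lift of $w_2(Y)$. So \eqref{congruences}, \eqref{wallcong}, \eqref{match} and \eqref{hessian} show that $\mathbf d\in\mathcal D$. By making $b_j(x)$ very negative for one pair with $b_j(h)>0$, we arrange $\alpha(\mathbf d)(x)>c_0$. Lemma~\ref{cubics} then supplies $|\Sigma|$ more pairs, satisfying \eqref{area}, whose systems add up to $\mathbf d$.

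Order all $N=k+N_1+|\Sigma|$ pairs by increasing $t_j(x)$. The right-hand side of \eqref{system} is now $\mathbf s_{M_0}$.

\medskip
\emph{Realisation in $L$.} Let $J\subset L$ be primitive, containing $\kappa$, of rank less than $\min b^\pm(S)-1$. We can find a vector $v$ with any prescribed products with $J$, and any prescribed square congruent to $r\kappa\cdot v$ modulo $2$. To do so, take a hyperbolic pair $e,f$ orthogonal to $J$ and a vector $v'\perp e,f$ with the prescribed products, and put $v=v'+e+mf$ for suitable $m$. Since $v\cdot f=1$, the lattice $J\oplus\Z v$ is again primitive. Each vector below is chosen in this way, with $J$ spanned by $P$ and the earlier choices. Condition (B4) leaves enough room.

First choose $v_0$ with $v_0^2=-2$, $y(\cdot)\cdot v_0=b_1$ and $v_0\cdot e_R=0$, and put $C_1=\dots=C_k=v_0$. Write $\rho_j=y+\sum_{i\leq j}t_iC_i$, a primitive embedding of $G$. For $j>k$ choose $C_j$ successively, with
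\[
\rho_{j-1}(\cdot)\cdot C_j=b_j,\qquad C_j^2=-2-rb_j(h).
\]
These equations also hold for $j\leq k$. By Proposition~\ref{flexible} and (B2), $C_j$ is represented by a Lagrangian sphere if $b_j(h)=0$, and by a symplectic sphere otherwise.

Evaluate the trilinear form on the right of \eqref{system} at $(\tau,z,z')$. The result is $\rho_N(z)\cdot\rho_N(z')-y'(z)\cdot y'(z')$. It vanishes, because $\tau$ is in the radical of $\mathbf s_{M_0}$. So $y'(z)\mapsto\rho_N(z)$ is isometric. Extend it, one basis vector at a time, to a primitive isometric embedding $P\to L$. By Proposition~\ref{flexible}, the extension is induced by a symplectomorphism $\varphi$.

There is some freedom in this extension. Put $N_0=y(G)+\Z v_0$, which has rank $n+2$. Since $\Sigma$ contains $0$ and a basis, the lattices $N_0+\Z e_R$ and $\rho_N(G)$ meet in $\Z\kappa$ and have primitive sum. So the products of the new vectors with $N_0+\Z e_R$ can be chosen freely, apart from their products with $\kappa$. We choose $\varphi(e_n),\dots,\varphi(e_{2n})$ to give a basis of $\Hom(N_0/\Z\kappa,\Z)$. We choose $\varphi(e_R)$ orthogonal to $N_0$, with $\varphi(e_R)\cdot e_R=1$.

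The map $T$ is now defined. Its image $I$ is primitive, of corank $q+k-1$. Its kernel is
\[
G\oplus\Z\zeta_1\oplus\dots\oplus\Z\zeta_{k-1},
\]
where $\zeta_j$ has coordinates $t_j=1$, $t_{j+1}=-1$ and all others zero. The lattice $I$ contains the hyperbolic pair $e_R,\varphi(e_R)$, orthogonal to $N_0$. It also contains classes of $\kappa$-degree $12$ and $13$, so it maps onto $\Hom(N_0,\Z)$. Adjusting a vector first by $I$ and then by this hyperbolic pair, we deduce from Proposition~\ref{flexible}:
\begin{enumerate}
\item[$(*)$] Every coset of $I$ contains the class of a Lagrangian sphere with any prescribed products with $N_0$ which vanish on $\kappa$.
\end{enumerate}
This property persists if $I$ is enlarged.

\medskip
\emph{Removing the classes $\zeta_j$.} For $j=k-1,k-2,\dots,1$ in turn we do the following. Note that $N_0=\rho_j(G)\oplus\Z v_0$. By $(*)$ there is a Lagrangian sphere $v$ which is part of a basis of $\coker T$, with $v\perp\rho_j(G)$ and $v\cdot v_0=1$. Apply the Dehn twist in $v$ to $C_{j+1},\dots,C_N$, and compose $\varphi$ with it. This replaces $T$ by
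\[
T+\lambda(\cdot)v,\qquad\text{where }\lambda=(T-\rho_j)(\cdot)\cdot v .
\]
The form $\lambda$ vanishes on $G$ and on $\zeta_i$ for $i<j$, while $\lambda(\zeta_j)=-1$. So $v$ is added to the image of $T$ and $\zeta_j$ is removed from its kernel. The twist fixes $\rho_j(G)$, so the restrictions of all the $b_i$ to $G$ are unchanged.

At the end, $\ker T=G$ and $\coker T=\Z^q$. Proposition~\ref{sum} gives a symplectic manifold $X_0$ with torsion-free homology and $b_3=2q$, and with the same system and $w_2$ as $M_0$. By Theorem~\ref{class}(a),
\[
X_0\cong M_0\,\#\,q(S^3\times S^3).
\]

\medskip
\emph{Passing from $M_0$ to $M$.} Extend each $u_i$ to $G$ by $u_i(\tau)=0$. By $(*)$ there are Lagrangian spheres $v_1,\dots,v_q$ forming a basis of $\coker T$, with $y(\cdot)\cdot v_i=u_i$ on $G$. Let $\psi$ be the product of their Dehn twists. Replace each $C_j$ by $\psi(C_j)$ and $\varphi$ by $\psi\varphi$. The $u_i$ vanish on $h$, $\tau$ and $x$, so Proposition~\ref{sum} still applies. It gives a simply connected symplectic manifold $X$ with $\chi(X)=\chi(X_0)=\chi(M)$.

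After composition with $\psi^{-1}$, the new map is $T+\sum\lambda_iv_i$. The restrictions of the $\lambda_i$ to $G$ are related to the $u_i$ by a unitriangular matrix. As $L=\operatorname{im}T\oplus\bigoplus\Z v_i$, the cokernel of the dual map is $G^*/(u_1,\dots,u_q)$. Hence $H_2(X)$ is isomorphic to $A=H_2(M)$.

Smoothly, $X$ is obtained from $X_0$ by cutting along $q$ parallel copies of the circle bundle of $S\subset Y$ and regluing by lifts of the Dehn twists. The bundle is trivial over $v_i$, since $S\cdot v_i=u_i(\tau)=0$. So $X_0$ and $X$ agree outside disjoint regions $B_i\subset X_0$ and $B_i'\subset X$, each a disc bundle over $S^1\times S^2$. The common complement $O$ is simply connected, and $H_2(O)$ maps onto both $H_2(X_0)$ and $H_2(X)$, by general position.

The sphere in $B_i$ represents $u_i$. So the natural map $X_0\to K(A,2)$ can be taken to be constant on the $B_i$, and it then defines a map $X\to K(A,2)$ which is constant on the $B_i'$. The induced map $H_2(X)\to A$ is onto. It is therefore an isomorphism, the two groups being isomorphic and finitely generated. It respects $w_2$, as one checks on $H_2(O)$.

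On each of $X_0$ and $X$, the equality of $w_2$ with the pull-back of $w=w_2(M)$ is realised by a $w$-twisted spin structure. These structures agree on $O$, since $O$ is simply connected. So $X_0$ and $X$ differ, up to bordism as in Theorem~\ref{class}(b), by the closed spin manifolds $B_i\cup-B_i'$ with constant maps. These bound, because $\Omega_6^{\mathrm{Spin}}=0$. Also $X_0$ is bordant in this sense to $M_0$, and $M_0$ is bordant to $M$ by the trace of the surgeries. Theorem~\ref{class}(b) gives $X\cong M$.

The resulting form on $M$ has class $h+\delta x$, with $\delta$ arbitrarily small, and $c_1^3=-r^3h^3$. The direction of $h$ approximates any direction of positive cube, and $h^3$ is arbitrarily large. Rescaling the forms and changing their sign proves the last assertions of the theorem.
\end{proof}

Finally, we point out why the method stops at $b_2=1$. After the perturbation, the Lagrangian spheres give symplectic spheres in $M$ on which $c_1$ vanishes. If $b_2=1$ and $c_1\neq0$, then $c_1$ is a non-zero multiple of $[\omega]$ and no such spheres exist. For an almost complex simply connected $M$ with $b_2=1$, Theorem~\ref{main} shows only that $M\#\CP^3$ is symplectic. In particular, it does not decide whether $\CP^3$ carries a non-standard symplectic form.

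\end{document}
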